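# LASCAR STRONG TYPES IN SIMPLE THEORIES NEED NOT BE STRONG TYPES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Kim proved that Lascar strong types are strong types in small simple theories. We show that this is false for simple theories in general, even for the theory of a graph. In fact every compact Hausdorff group is the Lascar group of a one-based simple theory. We also construct a simple theory without weak elimination of hyperimaginaries, in which forking differs from thorn-forking, and a simple theory of an abelian group $V$ with $V^{00}\neq V^0$.

§**1. Introduction.** A complete first order theory $T$ is *simple* if forking has local character. We shall verify simplicity through the theorem of Kim and Pillay.

**Fact 1.** ([KP]) *Suppose that an automorphism invariant relation $\bar a\downarrow_C B$, between finite tuples and sets, has the following properties.*

(i) (*Symmetry*) $\bar a\downarrow_C\bar b$ *iff* $\bar b\downarrow_C\bar a$.

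(ii) (*Transitivity*) *For $C\subseteq B\subseteq D$, $\bar a\downarrow_CD$ iff $\bar a\downarrow_CB$ and $\bar a\downarrow_BD$.*

(iii) (*Extension*) *For all $\bar a,B,C$ there is $\bar a'\equiv_C\bar a$ with $\bar a'\downarrow_CB$.*

(iv) (*Local Character*) *For all $\bar a,B$ there is $C\subseteq B$ with $|C|\le|T|$ and $\bar a\downarrow_CB$.*

(v) (*Finite Character*) *$\bar a\downarrow_CB$ iff $\bar a\downarrow_C\bar b$ for all finite $\bar b\subseteq B$.*

(vi) (*Independence Theorem*) *If $M$ is a model, $\bar a\downarrow_M\bar b$, $\bar c_1\downarrow_M\bar a$, $\bar c_2\downarrow_M\bar b$ and $\bar c_1\equiv_M\bar c_2$, then some $\bar c\downarrow_M\bar a\bar b$ satisfies $\bar c\equiv_{M\bar a}\bar c_1$ and $\bar c\equiv_{M\bar b}\bar c_2$.*

*Then $T$ is simple and $\downarrow$ is nonforking.*

Over a set that is not a model, (vi) requires $\bar c_1,\bar c_2$ to have the same Lascar strong type.

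**Definition 2.** $Autf(\mathcal C)$ is the group generated by the automorphisms of the monster model $\mathcal C$ that fix some small model pointwise. Its orbits are the *Lascar strong types* over $\emptyset$. The *Lascar group* is $Gal_L(T)=Aut(\mathcal C)/Autf(\mathcal C)$. It has the quotient topology from the space of types $tp(\sigma(M)/M)$, for any fixed small model $M$.

The Lascar group is always quasi-compact, and it is Hausdorff for simple $T$ (see [Z], [W]). We use the numbering of the arXiv version of Kim's note.

**Fact 3.** ([K, Proposition 13, Theorem 20]) *Let $T$ be simple.*

(1) *If $Lstp(\bar a)=Lstp(\bar b)$, then there are $\bar c$ and infinite sequences $I,J$ such that $\bar a^\frown I$, $\bar c^\frown I$, $\bar c^\frown J$, $\bar b^\frown J$ are indiscernible.*

(2) *If $T$ is countable and small, then Lascar strong types and strong types agree over every set.*

The conclusion of (2) was later proved for low theories by Buechler [B] and Shami [Sh], and for supersimple theories by Buechler, Pillay and Wagner [BPW]. To our knowledge it has remained open for simple theories in general. So has the stronger conjecture that simple theories eliminate hyperimaginaries, even in the one-based case [PW]. The recent counterexample to stable forking by Freitag and Mutchnik [FM] is supersimple, and therefore eliminates hyperimaginaries.

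The closest negative results lie outside first order simplicity. Every compact group is the Lascar group of some theory, by Bouscaren, Lascar and Pillay (see [Z]). Casanovas and Wagner [CW] found a non-eliminable hyperimaginary in a theory without the strict order property. Hrushovski [H] gave simple examples with connected Lascar group among Robinson theories, whose existentially closed models need not form an elementary class.

In this paper we settle these questions negatively.

- The Lascar groups of simple theories are exactly the compact Hausdorff groups (Theorem 11). Lascar strong types can differ from strong types in a one-based theory (Corollary 12), and in a graph (Theorem 13).
- A hyperimaginary in a simple theory need not even be interbounded with a sequence of imaginaries, and forking need not be thorn-forking (Theorem 19).
- A group definable in a simple theory can have a type-definable subgroup of bounded index which is not an intersection of definable subgroups (Theorem 25).

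We label pairs of points by finite approximations to elements of a compact group, and allow a free choice when several approximations are good enough. This is in the spirit of [H]. The difficulty is to make the generic structure first order. For this we give each point countably many exceptional neighbours, somewhat as in the nonlow theory of [CK]. Labels to these neighbours may be slightly wrong, provided they pass a finite test. The test becomes more lenient when neighbours are deleted, and this yields quantifier elimination.

Subsets of $\mathcal C$ are small, and $\langle X\rangle$ is the substructure generated by $X$. Empty structures are allowed. We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|$ for the distance from $t\in\mathbb T$ to $0$.

§**2. Labelled structures.** Fix a set $I$ and finite sets $D_i$ ($i\in I$). The language has unary function symbols $f_n$ ($n\in\omega$) and binary predicates "$c_i(x,y)=r$" ($i\in I$, $r\in D_i$). If $f_n(x)=y\ne x$, we write $x\to_ny$ and call this an *arrow of index $n$*. A *sink* is a point from which no arrow starts.

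**Definition 4.** A structure is *labelled* if each $c_i$ is a function into $D_i$, there is at most one arrow from any point to any other, and the arrows form no directed cycle. Its *restriction* to an arbitrary subset $X$ keeps the labels and arrows inside $X$. That is, $f_n(x)$ is reset to $x$ when $f_n(x)\notin X$.

Substructures are special restrictions, and a union of substructures is a substructure.

**Definition 5.** A class $\mathcal K$ of labelled structures, with infinite members, is *good* if the following hold.

(K1) $\mathcal K$ is closed under isomorphisms, ultraproducts and restrictions.

(K2) Let $C\cup\{x\}\in\mathcal K$ be finite, with $x\notin C$ and no arrow ending at $x$. For every finite $I_0\subseteq I$ and every $n_0$, there is a finite $I_1\supseteq I_0$ with this property. Let $A\in\mathcal K$, and let $\sigma:C\to A$ be an injection preserving $c_i$ for $i\in I_1$. Then $A$ is a substructure of some $A\cup\{x'\}\in\mathcal K$, with $x'\notin A$, such that on setting $\sigma(x)=x'$ the map $\sigma$ preserves $c_i$ for $i\in I_0$, and $f_n(x')=\sigma(f_n(x))$ for $n\le n_0$.

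In (K2), $\sigma$ need not respect the arrows of $C$.

**Proposition 6.** *If $\mathcal K$ is good, then it is the class of substructures of models of a complete theory $T$ with quantifier elimination. Hence if $A$ is a substructure of both $\mathcal C\models T$ and a small $B\in\mathcal K$, then $B$ embeds in $\mathcal C$ over $A$.*

*Proof.* By (K1), $\mathcal K$ has a universal axiomatization. Let $\theta(\bar x,\bar y)$ be quantifier free, and let $B\in\mathcal K$ satisfy $\theta(\bar b,\bar a)$.

**Claim** *There is a quantifier free $\psi(\bar y)$, true of $\bar a$, such that whenever $A'\in\mathcal K$ satisfies $\psi(\bar a')$, some extension of $A'$ in $\mathcal K$ satisfies $\exists\bar x\,\theta(\bar x,\bar a')$.*

*Proof of Claim.* Let $X$ consist of $\bar a,\bar b$ and the values at $(\bar b,\bar a)$ of all subterms in $\theta$. Let $n_0$ bound the indices of the function symbols in $\theta$. Put $S=X\cap\langle\bar a\rangle$. No arrow goes from $S$ to $X\setminus S$. By acyclicity, we can list $X\setminus S$ as $x_1,\dots,x_r$ so that no arrow goes from $x_j$ to a later $x_l$.

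Let $I^r$ index the labels occurring in $\theta$. For $j=r,\dots,1$, apply (K2) to the restriction to $S\cup\{x_1,\dots,x_j\}$, with $x=x_j$ and $I_0=I^j$. Call the resulting set $I^{j-1}$.

For $s\in S$ choose a term $t_s$ with $t_s(\bar a)=s$. Let $\psi$ say that the $t_s(\bar y)$ are distinct, that they have the same labels $c_i$ ($i\in I^0$) as $S$, and that they satisfy those equations $y_l=t_s(\bar y)$ and $f_n(t_s(\bar y))=t_{s'}(\bar y)$, $n\le n_0$, which hold at $\bar a$.

If $A'\models\psi(\bar a')$, start with $\sigma(s)=t_s(\bar a')$ and use (K2) to add images of $x_1,\dots,x_r$ in turn. We get an injection $\sigma$ on $X$ which sends $\bar a$ to $\bar a'$ and preserves the labels in $\theta$. It satisfies $f_n(\sigma x)=\sigma(f_nx)$ whenever $n\le n_0$ and $x,f_nx\in X$. By induction on subterms, $\theta(\sigma\bar b,\bar a')$ holds. This proves the claim.

By compactness, $\theta$ implies in $\mathcal K$ a finite disjunction $\Psi$ of such formulas $\psi$. Every existentially closed member of $\mathcal K$ satisfies $\forall\bar y(\exists\bar x\,\theta\leftrightarrow\Psi)$. Let $T$ consist of these sentences and the axioms of $\mathcal K$. Then $T$ eliminates quantifiers, and every member of $\mathcal K$ extends to a model of $T$. When $\bar y$ is empty, $\psi$ is the empty conjunction, so $T$ is complete. □

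§**3. Main theorems.** Let $G$ be a compact Hausdorff group. Fix a family of continuous bi-invariant pseudometrics $d$ separating the points of $G$. If $G$ is metrizable, take a single metric. For each $d$ and each $k\in\omega$, fix a finite set $D_{d,k}\subseteq G$ which contains $1$, is closed under inverses, and is $2^{-k}$-dense for $d$.

We use labels $c_{d,k}$ with values in $D_{d,k}$. We always require $c_{d,k}(x,x)=1$ and $c_{d,k}(y,x)=c_{d,k}(x,y)^{-1}$. Given a map $\pi$ from a labelled structure to $G$, put
$$\delta(x,y)=\pi(x)^{-1}\pi(y),\qquad e_{d,k}(x,y)=d\big(c_{d,k}(x,y),\delta(x,y)\big).$$
The *error* $e_{d,k}$ is symmetric in $x,y$. A label is *accurate* if its error is at most $2^{-k}$. An accurate value is always available. We drop $d$ from the subscripts, and conditions are meant for all $d$ and $k$.

**Definition 7.** $\mathcal K_G$ consists of the labelled structures admitting a map $\pi$ to $G$, called a *position map*, with the following properties.

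(G1) $e_k(x,y)\le2^{1-k}$. If no arrow joins $x$ and $y$, then $c_k(x,y)$ is accurate.

(G2) Suppose $x\to_ny$. Let $j$ be the least index of an arrow from $x$, and put $z=f_j(x)$, $m=k+2n+3$, $\eta=2^{2-m}$. Then $c_k(x,y)$ passes the *test*
$$d\big(c_k(x,y),\ c_m(x,z)\,c_m(z,y)\big)\le2^{-k}+(2j+1)\eta .$$

By (G1) the labels determine $\delta$. The test involves only $n$, $j$ and three labels. If $c_m(x,z)$ and $c_m(z,y)$ have error at most $2^{1-m}$, then their product is within $\eta$ of $\delta(x,y)$. In that case
$$e_k(x,y)\le2^{-k}+2j\eta\ \Longrightarrow\ \text{the test is passed}\ \Longrightarrow\ e_k(x,y)\le2^{-k}+(2j+2)\eta. \tag{1}$$
Since $j\le n$, we also have
$$(2j+2)\eta\le(n+1)2^{-k-2n}\le2^{-k-n}. \tag{2}$$

**Lemma 8.** *$\mathcal K_G$ is good.*

*Proof.* Any set of sinks with arbitrary positions and accurate labels lies in $\mathcal K_G$, so there are infinite members.

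(K1) On an ultraproduct, take the ultralimit of the position maps. The tests are first order, and the bound $2^{1-k}$ persists. Suppose that no arrow joins $x,y$ in the ultraproduct. For each $N$, almost no factor has an arrow of index less than $N$ between their coordinates. By (1) and (2), $e_k(x,y)\le2^{-k}+2^{-k-N}$. So the label is accurate.

A restriction clearly satisfies (G1). Let $x\to_ny$ survive in it, and let $j'\ge j$ be the new least index at $x$. If $j'=j$, the test is unchanged. If $j'>j$, then
$$e_k(x,y)\le2^{-k}+(2j+2)\eta\le2^{-k}+2j'\eta,$$
so the new test is passed by (1).

(K2) If $C$ is empty, add a sink with any position and accurate labels. Otherwise, first add an arrow from $x$ to each point of $C$ which does not yet receive one from $x$. Use distinct indices greater than $n_0$ and greater than all indices already used at $x$. The old tests are unchanged. The new tests concern accurate labels, so they are passed by (1). Thus we may assume that $x$ has an arrow to every point of $C$.

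Let $z$ be the target of the arrow of least index. Let $I_1$ consist of $I_0$ and all $(d,k+2n+3)$, where $(d,k)\in I_0$ and $n$ is the index of an arrow from $x$.

Given $\sigma:C\to A$, add a point $x'$ with $x'\to_n\sigma y$ exactly when $x\to_ny$. Choose $\pi(x')$ so that $\delta(x',\sigma z)=\delta(x,z)$. Assign labels as follows.

- Give $(x',\sigma z)$ all the labels of $(x,z)$.
- For the other $y\in C$, give $(x',\sigma y)$ the labels of $(x,y)$ indexed by $I_0$.
- Choose all remaining labels at $x'$ accurately.

The labels of $(x',\sigma z)$ have the same errors as before. They pass their tests, which involve no other pair of distinct points. The pairs $(\sigma z,\sigma y)$ lie in $A$ and satisfy (G1). So (1) applies to every test at $x'$, and the accurate labels pass. A label copied from $(x,y)$ passes because all three labels in its test are the original ones. By (1) and (2), its error is at most $2^{1-k}$. Hence $A\cup\{x'\}\in\mathcal K_G$. □

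Let $T_G$ be the theory given by Proposition 6, and fix a position map $\pi$ on its monster model $\mathcal C$.

**Lemma 9.** (Gluing) *Let $A=\bigcup_lA_l$, where the $A_l\in\mathcal K_G$ meet pairwise in common substructures. Let $\pi:A\to G$ restrict to a position map on each $A_l$. Give accurate labels to the pairs lying in no $A_l$. Then $A\in\mathcal K_G$.*

*Proof.* Every directed path, and every test, lies within a single $A_l$. □

**Proposition 10.** *$T_G$ is simple and one-based. Its nonforking relation is given by $A\downarrow_CB$ iff $\langle A\rangle\cap\langle B\rangle\subseteq\langle C\rangle$.*

*Proof.* We use Fact 1. Since $\langle X\rangle$ is the union of the countable sets $\langle x\rangle$, $x\in X$, we have (i), (ii), (iv) and (v). For (iii), glue a copy of $\langle\bar aC\rangle$ to $\langle BC\rangle$, disjointly over $\langle C\rangle$ and with the original positions. Then apply Proposition 6.

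For (vi), let $A,B,C_1,C_2$ be generated over $M$ by $\bar a,\bar b,\bar c_1,\bar c_2$. The isomorphism $C_1\to C_2$ over $M$ preserves $\delta$. It therefore preserves $\pi$, because $M\neq\emptyset$. Take a copy $C$ of $C_1$, with the same positions, meeting $A\cup B$ only in $M$. Glue the three structures
$$A\cup B,\qquad A\cup C\cong A\cup C_1,\qquad B\cup C\cong B\cup C_2,$$
and embed the result in $\mathcal C$ over $A\cup B$. By quantifier elimination, the image of $C$ is as required.

Finally, any $\bar a$ is independent of any model $M$ over $\langle\bar a\rangle\cap M\subseteq dcl(\bar a)$. So $T_G$ is one-based. □

**Theorem 11.** *For every compact Hausdorff group $G$, the one-based simple theory $T_G$ satisfies $Gal_L(T_G)\cong G$ as topological groups. If $G$ is metrizable, then $T_G$ is countable.*

*Proof.* An automorphism $\sigma$ preserves $\delta$. So $h(\sigma)=\pi(\sigma x)\pi(x)^{-1}$ does not depend on $x$, and $h:Aut(\mathcal C)\to G$ is a homomorphism. By gluing, $\mathcal C$ has sinks in every position. All sinks have the same type, so $h$ is onto. An automorphism with a fixed point lies in $\ker h$, so $Autf(\mathcal C)\subseteq\ker h$.

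Conversely, let $h(\sigma)=1$ and let $M$ be a small model. Glue a disjoint copy $N$ of $M$ to $M\cup\sigma M$. For $u\in N$ and $x\in M\cup\sigma M$, choose the accurate labels of $(u,x)$ as a function of $\delta(u,x)$ alone. Embed the result in $\mathcal C$ over $M\cup\sigma M$. Since $\pi\sigma=\pi$, the map $\sigma|M\cup id_N$ is an isomorphism of substructures. By quantifier elimination, $N$ is an elementary submodel and this map extends to an automorphism $\tau$. Now $\tau$ fixes $N$ and $\tau^{-1}\sigma$ fixes $M$, so $\sigma\in Autf(\mathcal C)$.

Thus $h$ induces a group isomorphism $Gal_L(T_G)\to G$. For $a\in M$ we have $h(\sigma)=\pi(a)\delta(a,\sigma a)\pi(a)^{-1}$. By (G1), this depends continuously on $tp(\sigma M/M)$. A continuous bijection from a quasi-compact space to a Hausdorff space is a homeomorphism. □

**Corollary 12.** *Let $G$ be connected and nontrivial. In $T_G$, every complete type of a nonempty tuple over $\emptyset$ is a strong type, and $G$ permutes the Lascar strong types extending it simply transitively. In particular, $T_G$ does not eliminate hyperimaginaries, and the Independence Theorem fails over $acl^{eq}(\emptyset)$.*

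*Proof.* The stabilizer of a class of a finite $\emptyset$-definable equivalence relation is an open subgroup of $Gal_L(T_G)$, so it is the whole group. The action on the Lascar strong types extending a complete type is transitive. It is free because $\pi(\sigma x)=h(\sigma)\pi(x)$.

The relation $\delta(x,y)=1$ is type-definable and bounded. If its classes were eliminable, they would be definable over $acl^{eq}(\emptyset)=dcl^{eq}(\emptyset)$, whereas automorphisms move them. The last assertion follows by [K, Corollary 9]. □

One binary relation is enough for a counterexample.

**Theorem 13.** *There is a graph with simple theory in which two vertices have the same strong type and different Lascar strong types over $\emptyset$.*

*Proof.* Take $G=\mathbb T$ with its usual metric. Let $R(x,y)$ say that $x\ne y$ and $\|c_6(x,y)\|\le1/16$. For distinct $x,y$, (G1) gives
$$\|\delta(x,y)\|\le1/32\ \Longrightarrow\ R(x,y)\ \Longrightarrow\ \|\delta(x,y)\|\le3/32 .$$
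The reduct $(\mathcal C,R)$ is simple. Every infinite set of vertices contains an edge. So any two terms of an infinite indiscernible sequence of the reduct are equal or adjacent. By Fact 3(1), vertices with the same Lascar strong type in the reduct are joined by a path of length at most $4$. They therefore satisfy $\|\delta(x,y)\|\le3/8$.

Now take sinks $a,b$ with $\delta(a,b)=1/2$. By Corollary 12 they have the same strong type in $T_{\mathbb T}$, and hence in the reduct. Their Lascar strong types in the reduct differ. □

§**4. Hyperimaginaries in simple theories.** The hyperimaginaries just found are bounded. So they do not refute *weak elimination*, the assertion that every hyperimaginary is interbounded with a sequence of imaginaries. To refute it, we replace $G$ by a Hilbert sphere.

We now use symmetric labels $c_k(x,y)\in2^{-k}\mathbb Z\cap[-1,1]$, with $c_k(x,x)=1$. The map $\pi$ takes values in the unit sphere of a real Hilbert space. Put $\delta(x,y)=\pi(x)\cdot\pi(y)$ and $e_k=|c_k-\delta|$. Again a label is *accurate* if $e_k\le2^{-k}$.

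For a point $x$ and $s\in\omega$, let $J_s(x)=\{n\le s:f_nx\ne x\}$, and put
$$\mu_s(x)=\max_{\|v\|\le1}\ \min_{n\in J_s(x),\ n+k\le s}\Big(2^{-k}+2^{-k-n}-\big|c_k(x,f_nx)-v\cdot\pi(f_nx)\big|\Big). \tag{3}$$
An empty minimum is $2$. Note that $\mu_s(x)$ does not depend on $\pi(x)$. Put $\eta_{-1}=1$ and $\eta_s=2^{-s-2}\eta_{s-1}/(2s+5)$.

Call $J_s(x)$, together with the labels in (3), the *$s$-data* of $x$. It has finitely many possible values. For each of them, $\mu_s(x)$ is a uniformly continuous function of the Gram matrix of the vectors $\pi(f_nx)$, $n\in J_s(x)$. (Represent these vectors by the columns of the square root of that matrix.) So we can fix an integer $m(s)$ and a function $\tilde\mu_s(x)$ with the following properties. The value $\tilde\mu_s(x)$ depends only on the $s$-data and on the labels $c_{m(s)}(f_nx,f_{n'}x)$, $n,n'\in J_s(x)$. Moreover,
$$|\tilde\mu_s(x)-\mu_s(x)|\le\eta_s$$
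whenever these last labels have error at most $2^{1-m(s)}$.

**Definition 14.** $\mathcal K_H$ consists of the labelled structures admitting a position map $\pi$ with the following properties.

(H1) If $x\to_ny$, then $e_k(x,y)\le2^{-k}+2^{-k-n}$. If no arrow joins $x$ and $y$, then $c_k(x,y)$ is accurate.

(H2) Every $x$ passes, for every $s$, the *$s$-th test* $\tilde\mu_s(x)\ge(2j+2)\eta_s$, where $j=|J_s(x)|$.

When the labels among the $f_nx$, $n\in J_s(x)$, satisfy (H1), we have
$$\mu_s(x)\ge(2j+3)\eta_s\ \Longrightarrow\ x\text{ passes the $s$-th test}\ \Longrightarrow\ \mu_s(x)\ge(2j+1)\eta_s. \tag{4}$$

**Lemma 15.** *Assume (H1). Suppose that $s=0$ or that $x$ passes the $(s-1)$-th test. Suppose also that the labels $c_k(x,f_nx)$ with $n+k=s$ are accurate. Then $x$ passes the $s$-th test.*

*Proof.* By (4), choose $v$ in the unit ball at which the terms of (3) with $n+k<s$ are all at least $\eta_{s-1}$. Put $\lambda=2^{-s-2}$ and $w=(1-\lambda)\pi(x)+\lambda v$. Those terms are concave, and by (H1) they are nonnegative at $\pi(x)$. So they are at least $\lambda\eta_{s-1}$ at $w$.

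The terms with $n+k=s$ are at least $2^{-s}$ at $\pi(x)$. So they are at least $2^{-s}-2\lambda\geq\lambda\eta_{s-1}$ at $w$. Hence $\mu_s(x)\ge(2s+5)\eta_s$. As $j\le s+1$, (4) applies. □

**Lemma 16.** *$\mathcal K_H$ is good.*

*Proof.* Infinite members and ultraproducts are treated as in Lemma 8, using the ultraproduct of the Hilbert spaces. In a restriction, the $s$-th test at $x$ is unchanged if $J_s(x)$ is unchanged. Otherwise $j$ drops by at least one and $\mu_s(x)$ does not decrease, so the new test is passed by (4).

For (K2), let $k_0$ bound $I_0$. Choose $s_0\ge n_0$ with $s_0\ge k_0+n$ for every index $n$ used at $x$. Replace the labels $c_k(x,f_nx)$ with $n+k>s_0$ by accurate ones. Add arrows from $x$ to the remaining points of $C$, with distinct indices greater than $s_0$. This changes no label $c_k$ with $k\le k_0$, no test at another point, and none of the tests at $x$ up to the $s_0$-th. The later tests at $x$ are passed by Lemma 15. So we may assume that $x$ has an arrow to every point of $C$.

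Choose $s_1$ with $s_1\ge k_0+n$ for every index $n$ now used at $x$. Put $I_1=I_0\cup\{m(0),\dots,m(s_1)\}$. Given $\sigma:C\to A$, add $x'$ with the arrows and the $s_1$-data of $x$, transported by $\sigma$. Then $\tilde\mu_s(x')=\tilde\mu_s(x)$ for $s\le s_1$. So $x'$ passes these tests, and $\mu_{s_1}(x')>0$ by (4).

Let $v$ attain this maximum. Put $\pi(x')=v+\sqrt{1-\|v\|^2}\,u$, where $u$ is a unit vector orthogonal to $v$ and $\pi(A)$. Then the copied labels satisfy (H1). Choose all other labels at $x'$ accurately. The remaining tests are passed by Lemma 15. □

Let $T_H$ be the resulting countable theory, and fix a position map $\pi$ on $\mathcal C\models T_H$. Lemma 9 holds for $\mathcal K_H$ with the same proof. Gluing many disjoint copies shows that $acl(X)=\langle X\rangle$. Let $P_X$ be the orthogonal projection onto the closed span of $\pi\langle X\rangle$.

**Proposition 17.** *$T_H$ is simple. We have $A\downarrow_CB$ iff $\langle A\rangle\cap\langle B\rangle\subseteq\langle C\rangle$ and $(1-P_C)\pi\langle A\rangle$ is orthogonal to $(1-P_C)\pi\langle B\rangle$.*

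*Proof.* The second condition is invariant, and it is equivalent to $P_{BC}\pi(a)=P_C\pi(a)$ for all $a\in\langle A\rangle$. So both conditions satisfy (i), (ii), (iv) and (v).

For (iii) and (vi), repeat the gluings of Proposition 10 with new positions. If the base is $M$, place the copy of a point $c$ at
$$P_M\pi(c)+\iota\big((1-P_M)\pi(c)\big),$$
where $\iota$ is a linear isometry into a new orthogonal summand. In (vi), corresponding points of $C_1,C_2$ have the same projection under $P_M$. By independence, the inner products on $A\cup C$ and $B\cup C$ are then those on $A\cup C_1$ and $B\cup C_2$. So the gluing applies. □

**Proposition 18.** *$T_H$ weakly eliminates imaginaries.*

*Proof.* Let $i=g(\bar a)$ be an imaginary, with $g$ a $\emptyset$-definable function. Put $A=\langle\bar a\rangle$ and $C=acl^{eq}(i)\cap\mathcal C\subseteq A$. Enumerate $A$ as $(a_l)$, let $q=tp(A/C)$, and regard $g$ as a function on the realizations of $q$. It suffices to show that $g$ is constant, for then $i\in dcl^{eq}(C)$.

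Call two realizations *disjoint* if they meet only in $C$. By P. M. Neumann's lemma, there is $A'\equiv_{Ci}A$ disjoint from $A$. Thus $g(A')=g(A)$.

Let $U$ be a realization disjoint from $A$, with $\pi(u_l)=\pi(a_l)$ for all $l$. Take a new copy $U^*$ with these same positions. Glue
$$A\cup A',\qquad A\cup U^*\cong A\cup U,\qquad A'\cup U^*\cong A'\cup A,$$
and embed the result over $A\cup A'$. Then $g(U^*)=g(A')=g(A)$, and so $g(U)=g(A)$.

By invariance and compactness, there is $\varepsilon>0$ such that $g(U)=g(W)$ whenever $U,W\models q$ are disjoint and $\|\pi(u_l)-\pi(w_l)\|<\varepsilon$ for all $l$.

Now let $U,W\models q$ be independent over $C$. If $\alpha^2+\beta^2=1$, the vectors
$$P_C\pi(u_l)+\alpha(1-P_C)\pi(u_l)+\beta(1-P_C)\pi(w_l)$$
have the same Gram matrix as the $\pi(u_l)$, and agree with $\pi$ on $C$. Move $(\alpha,\beta)$ from $(1,0)$ to $(0,1)$ in finitely many steps of length less than $\varepsilon$. Glue in a disjoint realization of $q$ at each intermediate step. We obtain $g(U)=g(W)$. Any two realizations of $q$ are both independent of a third, so $g$ is constant. □

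**Theorem 19.** *In the countable simple theory $T_H$, there is a hyperimaginary $e\notin bdd(\emptyset)$ such that every imaginary in $bdd(e)$ lies in $dcl^{eq}(\emptyset)$. So $T_H$ does not weakly eliminate hyperimaginaries. Moreover, forking and thorn-forking differ in $T_H^{eq}$.*

*Proof.* Take distinct sinks $a,b$ with $\pi(a)=\pi(b)$. Let $e$ be their class under the type-definable equivalence relation $\delta(x,y)=1$. There are unboundedly many pairwise orthogonal sinks, so $e\notin bdd(\emptyset)$. An imaginary $i\in bdd(e)$ lies in $acl^{eq}(a)\cap acl^{eq}(b)$. Hence $acl^{eq}(i)\cap\mathcal C\subseteq\{a\}\cap\{b\}=\emptyset$. By Proposition 18, $i\in dcl^{eq}(\emptyset)$.

By Proposition 18, the lattice of algebraically closed subsets of $\mathcal C^{eq}$ is isomorphic to the lattice of substructures of $\mathcal C$, which is distributive. When the former lattice is modular, thorn-independence of $A,B$ over $C$ is equivalent to $acl^{eq}(AC)\cap acl^{eq}(BC)=acl^{eq}(C)$ ([A]). So $a,b$ are thorn-independent over $\emptyset$. But $tp(a/b)$ forks over $\emptyset$ by Proposition 17. □

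§**5. Connected components in simple theories.** Our last construction places the labels on a group. Its outline is that of a Hrushovski amalgamation, and the confined sets below are modelled on those of Hall's free projective planes [Ha].

Consider $\mathbb Q$-vector spaces $V$ with unary labels $c_k(v)\in2^{-k}\mathbb Z/\mathbb Z$, where $c_k(0)=0$, and with a family of *clusters*. A cluster is an injection $\beta$ from a nonempty subset of $\omega$ into $V\setminus\{0\}$. Distinct clusters have disjoint ranges, and we often identify a cluster with its range. We call $\beta(n)$ a *member of index $n$*. Clusters are coded by the binary relations $E_{n,n'}$ consisting of the pairs $(\beta(n),\beta(n'))$. Substructures are subspaces with the restricted clusters.

**Definition 20.** Let $W$ be a subspace, and let $Y$ be a nonempty finite set of members. A cluster $\beta$ meeting $Y$ is *free in $Y$ over $W$* if some linear form is $1$ on $Y\cap\beta$ and $0$ on $W\cup(Y\setminus\beta)$. If no cluster is free, $Y$ is *confined over $W$*. We call $W$ *closed*, written $W\le V$, if it contains every cluster that meets it and every set confined over it.

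By linear algebra, $Y$ is confined over $W$ iff for each $\beta$ meeting $Y$ there is an equation
$$\sum_{y\in Y}r_yy=w_\beta\in W\quad\text{with}\quad\sum_{y\in Y\cap\beta}r_y\ne0. \tag{5}$$
A *confining formula* $\chi(\bar y,\bar w)$ says that the $\bar y$ are distinct members of given indices, divided among clusters in a given way, and satisfying given equations (5).

It follows that $\le$ is transitive and is preserved by ultraproducts. Closed subspaces are preserved by intersections and directed unions. We write $cl(X)$ for the least closed subspace containing $X$. If $A\le V$, then a coset of $A$ other than $A$ contains at most one member of each index, since two such members would be confined over $A$.

Fix a bijection $h:\mathbb Q^\times\to\omega$. Given a homomorphism $\pi:V\to\mathbb T$, put $e_k(v)=\|c_k(v)-\pi(v)\|$, and define accuracy as before.

**Definition 21.** $\mathcal K_V$ consists of the structures in which $\{0\}$ is closed and which admit $\pi$ with the following properties.

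(V1) $e_k(v)\le2^{1-k}$. If $v$ is not a nonzero multiple of a member, then $c_k(v)$ is accurate.

(V2) Let $\beta$ be a cluster with least index $j$. Let $v=q\beta(n)$ and $u=q\beta(j)$, where $q\in\mathbb Q^\times$. Put $m=k+2n+h(q)+3$ and $\eta=2^{2-m}$. Then $c_k(v)$ passes the test
$$\|c_k(v)-c_m(u)-c_m(v-u)\|\le2^{-k}+(2j+1)\eta.$$

The implications (1) hold for this test, and (2) holds with $2^{-k-n-h(q)}$ on the right. So the proof of (K1) in Lemma 8 shows that $\mathcal K_V$ is closed under substructures and ultraproducts. It is therefore a universal class.

**Lemma 22.** *Let $A\le V\in\mathcal K_V$, and let $\chi(\bar y,\bar w)$ be a confining formula. Only finitely many tuples of members outside $A$ satisfy $\chi$ when its equations are read modulo $A$.*

*Proof.* Suppose there are infinitely many. By the $\Delta$-system lemma, we may assume that they consist of a common part and nonempty parts $Y_1,Y_2,\dots$, where no cluster meets two of these parts. Let $W$ be spanned by $A$, $\bar w$ and the common part. Each $Y_i$ is confined over $W$.

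Take $N>\dim(W/A)$ and $Y=Y_1\cup\dots\cup Y_N$. By removing free clusters one at a time, list the clusters meeting $Y$ as $\beta_1,\dots,\beta_t$, with linear forms $\lambda_l$ such that $\lambda_l$ is $1$ on $Y\cap\beta_l$ and vanishes on $A$ and on $Y\cap\beta_{l'}$ for $l'<l$.

Let $\beta_{l_i}$ be the last cluster meeting $Y_i$. By (5), there is $w_i\in W$ in the span of $Y_i$ with $\lambda_{l_i}(w_i)\ne0$. Also $\lambda_l(w_i)=0$ for $l>l_i$. The $l_i$ are distinct, so $w_1,\dots,w_N$ are linearly independent modulo $A$. This is a contradiction. □

Taking $A=\{0\}$, we see that $cl(X)\subseteq acl(X)$. For general closed $A$ and finite $\bar a$, iterating the lemma shows that $cl(A\bar a)$ has countable dimension over $A$, and so has only countably many members outside $A$.

Call $V$ a *free sum* of $B$ and $C$ over $A$ if $V=B+C$, $B\cap C=A$, $A\le B$, $A\le C$, and every cluster lies in $B$ or in $C$. Then $B\le V$. Indeed, if a finite set $Y$ of members is not contained in $B$, then $Y\setminus B$ has a free cluster over $A$, and the witnessing form on $C$ extends by zero on $B$. Likewise $C\le V$.

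Any $B,C\in\mathcal K_V$ with a common closed subspace $A$ have a free sum in $\mathcal K_V$: extend $\pi$ additively and label the new vectors accurately.

The next lemma replaces (K2).

**Lemma 23.** *Let $A_0\le B_0\in\mathcal K_V$ be finite-dimensional, let $Z\subseteq B_0$ be finite, and let $r\in\omega$. There are a finite $Z'\subseteq A_0$ and $r'\in\omega$ with the following property. Let $A'\in\mathcal K_V$, and let $\sigma:A_0\to A'$ be a linear map which is injective on $Z'$ and preserves $c_k$ on $Z'$ for $k\le r'$. Then there are $A'\le B'\in\mathcal K_V$ and a linear extension $\tau:B_0\to B'$ of $\sigma$ such that:*

(a) *$B'=A'+\tau B_0$ and $\tau^{-1}(A')=A_0$;*

(b) *$\tau$ is injective on $Z$ and preserves $c_k$ on $Z$ for $k\le r$;*

(c) *for $n,n'\le r$, the $E_{n,n'}$-pairs in $B'\setminus A'$ are exactly the images of those in $B_0\setminus A_0$.*

*Proof.* Assume $B_0\ne A_0$. Members of distinct clusters outside $A_0$ are linearly independent modulo $A_0$, as one sees by removing free clusters. So there are finitely many such clusters. If there are any, choose a finite set $Y$ containing an affine basis of each. A free cluster $\beta$ in $Y$ gives a form $\lambda$ which is $1$ on $\beta$, and $0$ on $A_0$ and on every other cluster. If there are none, take any nonzero $\lambda$ vanishing on $A_0$, and let $\beta$ be empty. By induction on $\dim(B_0/A_0)$, it suffices to treat the case $A_0=\ker\lambda$. We may assume $Z\not\subseteq A_0$.

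Put $Z_1=\{z/\lambda(z):z\in Z\setminus A_0\}$. Choose $N\ge r$ bounding the indices of the members in $Z_1$, and the least index of $\beta$ if $\beta\neq\emptyset$. Define a finite cluster $\beta'$ by restricting $\beta$ to indices at most $N$, and adjoining the nonmembers in $Z_1$ with distinct indices greater than $N$.

The labels of $B_0$ pass the tests (V2) for $\beta'$. For old members, the tests are unchanged. The adjoined vectors are not multiples of members, so their multiples are accurately labelled and (1) applies.

Let $w$ be the member of $\beta'$ of least index, and put
$$Z'=\{z-\lambda(z)w:z\in Z\cup\beta'\}.$$
Note that $0\in Z'$. Let $r'\ge r$ bound the numbers $m$ in the tests for $c_k(z)$, where $z\in Z\setminus A_0$ and $k\le r$.

Given $\sigma$, put $B'=A'\oplus\mathbb Qw'$, $\tau(w)=w'$ and $\pi(qw')=\pi(qw)$ for $q\in\mathbb Q$. Then $\tau$ is injective on $Z\cup\beta'\cup\mathbb Qw$. Let $\tau\beta'$ be the only new cluster. The form with kernel $A'$ and value $1$ at $w'$ shows that $A'\le B'$, and hence $\{0\}\le B'$.

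Copy all labels from $\mathbb Qw$ to $\mathbb Qw'$. Copy $c_k(z)$ to $\tau z$ for $z\in Z\setminus A_0$ and $k\le r$. Choose the other new labels accurately. The labels on $\mathbb Qw'$ keep their errors. Every copied label passes its test, because all three labels in that test are the original ones. By (1) and (2), its error is at most $2^{1-k}$. The accurate labels pass by (1). So $B'\in\mathcal K_V$, and (a)–(c) hold. □

Call $M\in\mathcal K_V$ *rich* if, whenever $A\le M$ and $A\le B\in\mathcal K_V$ with $B$ countable, $B$ embeds over $A$ onto a closed subspace of $M$. Iterating free sums shows that every member of $\mathcal K_V$ is closed in a rich one. By back and forth, isomorphisms between countable closed subspaces of rich structures are elementary. In particular, rich structures share a complete theory $T_V$.

**Lemma 24.** *If $M$ is rich and $\mathcal U$ is a nonprincipal ultrafilter on $\omega$, then $N=M^\omega/\mathcal U$ is rich.*

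*Proof.* Let $A\le N$ and $A\le B$, with $B$ countable. Exhaust $B$ by increasing finite sets $Z_r$. Let $B_r$ be the span of $Z_r$, and put $A_r=A\cap B_r\le B_r$. By lifting a basis, choose linear maps $\sigma_i:A\to M$ with $a=(\sigma_ia)_{\mathcal U}$. Put $A^i=cl(\sigma_iA)$.

For each $r$, almost every $\sigma_i$ meets the requirements of Lemma 23 for $A_r,B_r,Z_r,r$. So we can choose $r(i)$ tending to infinity along $\mathcal U$, and apply that lemma for almost all $i$. We get $A^i\le B^i$ and $\tau_i:B_{r(i)}\to B^i$. Since $M$ is rich, we may take $B^i\le M$.

The ultraproducts satisfy $A\le A^*\le B^*\le N$. Put $\tau(b)=(\tau_ib)_{\mathcal U}$. This is a linear injection $B\to B^*$ which fixes $A$ and preserves all labels, and $\tau B\cap A^*=A$. Let $C=A^*+\tau B$.

By (c), a member of $B^*$ outside $A^*$ has the form $(\tau_iy_i)_{\mathcal U}$, where the $y_i\in B\setminus A$ are members of one index. Suppose it is congruent to $\tau b$ modulo $A^*$. By (a), $y_i\in b+A$ for almost all $i$, so $y_i$ is almost everywhere constant. Using (c) again, we see that the clusters meeting $C\setminus A^*$ are exactly the images of the clusters of $B$ outside $A$. Thus $\tau$ is an embedding, $C$ contains every cluster that meets it, and $C$ is a free sum of $A^*$ and $\tau B$ over $A$. In particular $\tau B\le C$.

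It remains to show that $C\le B^*$. Otherwise some set $Y\subseteq B^*$ is confined over $C$ and not contained in $C$. Discarding $Y\cap C$, we may assume that $Y$ is disjoint from $C$. Then $Y$ satisfies a confining formula $\chi(\bar y,\tau\bar b)$ modulo $A^*$, for some $\bar b\in B$.

By (a) and (c), $Y$ is enumerated by $(\tau_i\bar y_i)_{\mathcal U}$, where almost every $\bar y_i$ is a tuple of members of $B\setminus A$ satisfying $\chi(\bar y,\bar b)$ modulo $A$. By Lemma 22, $\bar y_i$ is almost everywhere constant. So $Y\subseteq\tau B$, a contradiction. □

**Theorem 25.** *The countable theory $T_V$ is simple. Its universe $V$ is a divisible abelian group, and $\ker\pi$ is a $\emptyset$-type-definable subgroup with quotient $\mathbb T$ which lies in no proper definable subgroup. In particular, $V^{00}_A\ne V^0_A=V$ for every small set $A$.*

*Proof.* Work in $V=\mathcal C\models T_V$. Since $cl\subseteq acl$, being closed depends only on the type of a subspace, and elementary submodels are closed. The rich model of Lemma 24 is $\aleph_1$-saturated. Hence isomorphisms between countable closed subspaces of $\mathcal C$ are elementary. By directed unions, the same holds for small closed subspaces.

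Every small $B\in\mathcal K_V$ is closed in a small rich model, and so embeds onto a closed subspace of $\mathcal C$. It follows that if $A\le\mathcal C$ and $A\le B$, then there is such an embedding over $A$.

Define $A\downarrow_CB$ to mean that $cl(ABC)$ is a free sum of $cl(AC)$ and $cl(BC)$ over $cl(C)$. We check Fact 1. Invariance and (i) are clear, and (iii) follows from the existence of free sums.

For (ii), let $C\subseteq A$ and $C\subseteq B\subseteq D$ all be closed. Suppose $A\downarrow_CD$. Then $A+D$ is also a free sum of $A+B$ and $D$ over $B$. So $A+B$ is closed, and it is a free sum of $A$ and $B$ over $C$. Thus $A\downarrow_CB$ and $A\downarrow_BD$. Conversely, these two relations give $cl(AD)=A+D$ and $A\cap D=C$, and they place every cluster of $A+D$ in $A$ or $D$. Property (v) follows from (ii) and directed unions.

For (iv), by (ii) we may assume that $B$ is closed. By the remark after Lemma 22, there is a countable $C_0\subseteq B$ such that $A=cl(\bar aC_0)$ spans $cl(\bar aB)$ over $B$ and contains all its members outside $B$. Then $\bar a\downarrow_{A\cap B}B$.

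For (vi), let $A,B,C_1,C_2$ be the closures over $M$ of the given tuples, and let $C$ be a copy of $C_1\cong C_2$. Form the vector space $A\oplus_MB\oplus_MC$, with the clusters of its three summands and the additive extension of $\pi$. Label $A+B$ as in $\mathcal C$, label $A+C$ like $A+C_1$, and label $B+C$ like $B+C_2$. These labellings agree on the overlaps $A,B,C$. Label all other vectors accurately.

The result is a free sum over $M$ of any one summand and the sum of the other two. So it lies in $\mathcal K_V$, and $A+B$, $A+C$, $B+C$ are closed in it. Embed it onto a closed subspace of $\mathcal C$ over $A+B$. The image of $C$ is as required. Hence $T_V$ is simple.

By (V1), $\pi(v)=0$ iff $\|c_k(v)\|\le2^{1-k}$ for all $k$. So $\ker\pi$ is type-definable over $\emptyset$. A line without clusters, with any homomorphism to $\mathbb T$ and accurate labels, belongs to $\mathcal K_V$. So $\pi$ is onto. A definable subgroup containing $\ker\pi$ has bounded index, hence finite index. But a divisible group has no proper subgroup of finite index. □

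We end with a remark on the scope of these examples. By the positive results quoted in §1, the theory $T_{\mathbb T}$ is neither small, nor low, nor supersimple. We do not know whether every small simple theory eliminates hyperimaginaries of infinite tuples.
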